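\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sc}{\mathcal{S}^1}
\newcommand{\win}{\omega_{\scriptscriptstyle in}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Var}{\operatorname{Var}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{Global Regularity of the De Gregorio Model on the Circle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The De Gregorio model is the Constantin-Lax-Majda equation with a convection
term added. Its smooth solutions on the circle have been conjectured to exist
for all time. This was known for vorticity of one sign, near the ground states,
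and for odd vorticity with one sign on a half period. We prove the conjecture.
Every Lipschitz initial vorticity on the circle generates a global solution,
with no condition on its sign, symmetry, mean or size. The Lipschitz threshold
is optimal in the H\"older scale. On the whole line we show that compactly
supported Lipschitz data can blow up only by spreading to infinity. The proof
rests on an exact identity for pairs of particles, which leads to a universal
distortion bound for the flow map where the stretching is strong.
\end{abstract}

\section{Introduction}

Let $\Omega$ be the circle $\Sc=\R/2\pi\mathbb Z$ or the line $\R$.
Constantin, Lax and Majda \cite{CLM} proposed the equation
$$\partial_t\omega=\omega H\omega$$
as a model of vortex stretching in the 3D Euler equations, and showed by an
explicit formula that its smooth solutions can blow up. De Gregorio \cite{DG}
restored the convection, arriving at
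\begin{equation}\label{DG}
\partial_t\omega+u\partial_\theta\omega=\omega\partial_\theta u,\qquad
\partial_\theta u=H\omega,\qquad \omega(0,\cdot)=\win .
\end{equation}
The Hilbert transform $H$ is the principal value convolution with
$\frac1{2\pi}\cot\frac\theta2$ on $\Sc$ and with $\frac1{\pi\theta}$ on $\R$. Its
symbol is $-i\operatorname{sgn}k$. We use the gauge $u(t,0)=0$; another gauge
only translates the solution. Data in $H^1(\Omega)$, with compact support if
$\Omega=\R$, generate a unique local solution (see the Appendix).

The computations of Okamoto, Sakajo and Wunsch \cite{OSW} led to the conjecture
that all smooth solutions of \eqref{DG} on $\Sc$ are global. Elgindi and Jeong
\cite{EJ} conjectured the same for $C^1$ data; see also \cite{Chen}. Three
classes of data have been treated. Jia, Stewart and \v Sver\'ak \cite{JSS}
handled perturbations of the ground states $A\sin(\theta-\theta_0)$. Lei, Liu
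and Ren \cite{LLR} found that $\|\sqrt\omega\|_{H^1}$ is conserved, and deduced
global well-posedness when $\win\ge0$ and $\sqrt{\win}\in H^1$. Chen \cite{Chen},
and recently Hou, Qin and Song \cite{HQS}, obtained global solutions for odd
data which have one sign on a half period and satisfy further conditions at
their zeros. On $\R$ the analogous statement is false: Chen, Hou and Huang
\cite{CHH} constructed a blow-up from data in $C_c^\infty(\R)$.

In this paper we prove the conjecture on the circle. All we require of
$\win\in H^1$ is that it be Lipschitz in the mean square sense at each of its
zeros:
\begin{equation}\label{L}
\sup_{0<r<1}\ \frac1r\int_{z-r}^{z+r}|\partial_\theta\win|^2\,d\theta<\infty
\qquad\text{whenever }\win(z)=0 .
\end{equation}
The bound may depend on $z$, and the zero set may be infinite.

\begin{thm}\label{circle}
Let $\win\in H^1(\Sc)$ satisfy \eqref{L}. Then \eqref{DG} has a unique global
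solution $\omega\in C([0,\infty);H^1)\cap C^1([0,\infty);L^2)$. If moreover
$\win\in H^s$ for some $s>1$, the solution stays in $H^s$.

In particular, the solution is global for every Lipschitz $\win$ and for every
$\win\in H^s(\Sc)$ with $s>\frac32$, and every smooth initial vorticity on
$\Sc$ generates a global smooth solution.
\end{thm}

\begin{rem}
Both regularity thresholds are sharp. For every $\alpha<1$ and $s<\frac32$, Chen
\cite[Theorem 3]{Chen} constructed data in $C^\alpha\cap H^s(\Sc)$ whose
solutions blow up. In particular \eqref{L} cannot be dropped. Nor can the
convection be weakened: with $au\partial_\theta\omega$ in place of
$u\partial_\theta\omega$, the datum $-\sin\theta$ blows up for each $0<a<1$
\cite{HQS}. Our proof does not decide the endpoint space $H^{3/2}$, and it gives
no bound on the growth of the solution as $t\to\infty$.
\end{rem}

\begin{rem}\label{compare}
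If $\win=f^2$ with $f\in H^1$ and $f(z)=0$, then
$f^2\le r\|\partial_\theta f\|_{L^2}^2$ on $[z-r,z+r]$, so the supremum in
\eqref{L} is at most $4\|\partial_\theta f\|^4_{L^2}$. Thus \eqref{L} holds for
all the data in \cite[Theorem 1.1]{LLR}. Within their odd class, the theorems of
\cite{Chen,HQS} also admit some non-Lipschitz data which violate \eqref{L}.
\end{rem}

The circle enters the proof only through the fact that an arc cannot become
longer than $2\pi$. On the line, the same argument shows that expansion, which
is seen in the singular solutions of \cite{CHH,HTW}, is necessary for blow-up.

\begin{thm}\label{line}
Let $\win\in H^1(\R)$ have compact support and satisfy \eqref{L}. Suppose that
the maximal existence time $T$ is finite. Then the diameter of the support of
$\omega(t,\cdot)$ is unbounded on $[0,T)$, and
\begin{equation}\label{expand}
\limsup_{t\to T}\big|\{\theta\in\R:(T-t)H\omega(t,\theta)\ge1\}\big|=\infty .
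\end{equation}
Consequently $\limsup_{t\to T}(T-t)\|\omega(t,\cdot)\|_{L^p}=\infty$ for every
$1\le p<\infty$. In particular, if $\win$ does not change sign, then the
solution is global.
\end{thm}

By Remark \ref{compare}, the last assertion extends the global existence result
of \cite{LLR} on $\R$. It applies, for instance, to $(1-\theta^2)_+$.

The proof has two ingredients. Put $h=H\omega$. Let $x(t),y(t)$ be two
particles, and let $\av{\cdot}$ and $\Var$ denote the mean and the variance over
the interval between them. The first ingredient is the identity
\begin{equation}\label{two}
\frac{d}{dt}\av h=\frac12\big(\av h^2-\av\omega^2+m^2\big)
+\Var h-\Var\omega-P(x,y).
\end{equation}
Here $m$ is the conserved mean of $\omega$ on $\Sc$, $m=0$ on $\R$, and $P$ is a
\emph{positive semidefinite kernel}. For $x=y$ this is a Riccati equation with a
force $P(x,x)\ge0$, and that case is not new. The sign of the force was
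discovered by Bauer, Kolev and Preston \cite{BKP} in their study of the Wunsch
equation (see also \cite{PW}), and Hou, Qin and Song \cite{HQS} use a
non-negative Lagrangian force to control the amplification of vorticity in
\eqref{DG}. What we need is the positivity of the whole kernel.

The second ingredient is that, because of this positivity, the inequality
\begin{equation}\label{schwarz}
h(x)h(y)\le\av h^2
\end{equation}
is propagated, up to small errors, among strongly stretched particles. For
$h>0$, \eqref{schwarz} is the integrated form of the statement that $u$ has
non-positive Schwarzian derivative. Using such a sign to control distortion is a
classical idea in one-dimensional dynamics \cite{dMvS}, and we propagate it by a
first breakdown argument for pairs of points, in the spirit of \cite{KNV}. The
ratio of the two sides of \eqref{schwarz}, suitably corrected, decreases in
time, and its total decrease bounds the distortion of the flow by an absolute
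constant. Near a zero $z(t)$ at which a singularity might form, this gives
$|\omega(t,\theta)|\lesssim|\theta-z(t)|$ for strongly stretched particles. On
the circle the right side is bounded.

For further work on \eqref{DG}, concerning excited states, forcing and stronger
convection, see \cite{GJ,PC}, \cite{CFM} and \cite{HQS2} respectively. Section 2
proves \eqref{two} and collects its consequences for a single particle. Section 3
contains the distortion estimate. Theorems \ref{circle} and \ref{line} are proved
in Section 4, and the local theory is recalled in the Appendix.

\section{A Two-Point Identity along the Flow}

Functions on $\Sc$ are regarded as periodic functions on $\R$. For a continuous
$f$ and $x,y\in\R$ we write
$$\av f_{x,y}=\int_0^1f(x+r(y-x))\,dr,\qquad
\Var_{x,y}f=\av{f^2}_{x,y}-\av f_{x,y}^2,$$
and we drop the subscripts when the interval is clear. Given $h$, set
$g_x(\theta)=\av h_{x,\theta}$ and
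\begin{equation}\label{P}
P(x,y)=\frac1{2\pi^2}\iint_{\R^2}
\frac{(g_x(\theta)-g_x(\theta'))(g_y(\theta)-g_y(\theta'))}{(\theta-\theta')^2}
\,d\theta\,d\theta' .
\end{equation}
The integral is over $\R^2$ in the periodic case too. Since $P(x,y)$ is an inner
product of $g_x$ and $g_y$,
\begin{equation}\label{psd}
P(x,x)\ge0,\qquad P(x,y)^2\le P(x,x)P(y,y).
\end{equation}

\subsection{Derivation of the identity}

\begin{lem}\label{comm}
Let $\omega\in H^1(\Omega)$ have mean zero if $\Omega=\Sc$ and compact support
if $\Omega=\R$. Let $\partial_\theta u=h=H\omega$ and
$\Gamma=uH\omega-H(u\omega)$. Then $P(x,y)$ is finite and depends continuously on
$(\omega,x,y)\in H^1\times\R^2$, and for $x\ne y$
\begin{equation}\label{Gamma}
\frac{\Gamma(y)-\Gamma(x)}{y-x}=\frac12\big(\av h^2+\av\omega^2\big)-P(x,y).
\end{equation}
\end{lem}

\begin{proof}
Adding a constant to $u$ does not change $\Gamma$. Let first $\omega$ be a
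trigonometric polynomial, and write $u=\Re G$ with
$G=\sum_{k\ge1}c_ke^{ik\theta}$. Then $G'=h-i\omega$, so that
$\Gamma=\Re\,(1-iH)(uG')$. The symbol of $1-iH$ is $1-\operatorname{sgn}k$,
$u=\frac12(G+\overline G)$, and the zero mode of $\overline GG'$ is imaginary.
Hence
\begin{equation}\label{GammaF}
\Gamma(\theta)=\Re\sum_{k<l}ik\,c_k\overline{c_l}\,e^{i(k-l)\theta}.
\end{equation}
From $\frac{e^{ik\theta}-e^{ikx}}{\theta-x}
=i\int_0^ke^{i\nu\theta}e^{i(k-\nu)x}d\nu$ we get
$$g_x(\theta)=\Re\int_0^\infty e^{i\nu\theta}B_x(\nu)\,d\nu,\qquad
B_x(\nu)=i\sum_{k>\nu}c_ke^{i(k-\nu)x}.$$
Put $\ell=y-x$ and $n=\min(k,l)$. By Plancherel's theorem,
\begin{equation}\label{PF}
P(x,y)=\Re\int_0^\infty\nu B_x\overline{B_y}\,d\nu
=\Re\sum_{k,l}c_k\overline{c_l}\,e^{ikx-ily}\int_0^n\nu e^{i\nu\ell}\,d\nu .
\end{equation}
We insert
$$\ell^2\int_0^n\nu e^{i\nu\ell}d\nu=-1+e^{in\ell}-in\ell e^{in\ell}.$$
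Note that $e^{ikx-ily+in\ell}$ equals $e^{i(k-l)y}$ for $k\le l$ and
$e^{i(k-l)x}$ for $k\ge l$. In view of \eqref{GammaF}, the three terms
contribute to $\ell^2P(x,y)$ the amounts
$$-\Re\big(G(x)\overline{G(y)}\big),\qquad
\tfrac12|G(x)|^2+\tfrac12|G(y)|^2,\qquad -\ell\,(\Gamma(y)-\Gamma(x)).$$
The first two add up to
$\frac12|G(y)-G(x)|^2=\frac12\ell^2(\av h^2+\av\omega^2)$, which proves
\eqref{Gamma}. On $\R$ the same computation applies, with integrals in place of
sums, when $\widehat\omega\in C_c^\infty(\R\setminus\{0\})$.

By \eqref{PF} and Minkowski's inequality,
$P(x,x)^{1/2}\le\sum_kk|c_k|\lesssim\|\omega\|_{H^1}$, and likewise on $\R$.
Fatou's lemma extends this bound to $H^1$. As $g_x$ is linear in $\omega$ and
translations act continuously on $H^1$, the continuity of $P$ follows. Finally,
$\Gamma(x)$ is continuous in $\omega\in H^1$. This is clear on $\Sc$. On $\R$ it
follows from $\Gamma(x)=\frac1\pi\int g_x\omega\,d\theta$ and Hardy's inequality
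$\|g_x\|_{L^2}\le2\|h\|_{L^2}$. So \eqref{Gamma} holds in general by density.
\end{proof}

Let now $\omega$ be the solution given by Lemma \ref{local}. Let $\phi(t,\xi)$ be
the flow of $u$, with $\phi(0,\xi)=\xi$, and let $J=\partial_\xi\phi$. We call
$\xi$ the label of the particle $\phi(t,\xi)$. Then
\begin{equation}\label{lag}
J(t,\xi)=\exp\int_0^th(s,\phi(s,\xi))\,ds,\qquad
\omega(t,\phi(t,\xi))=\omega(0,\xi)J(t,\xi).
\end{equation}

\begin{prop}
The identity \eqref{two} holds for $x=\phi(t,\xi_1)$ and $y=\phi(t,\xi_2)$, for
all $\xi_1,\xi_2\in\R$. Its right side is continuous in $(t,\xi_1,\xi_2)$.
\end{prop}

\begin{proof}
Let $\eta=\omega-m$, so that
$\partial_t\omega=2h\eta-\partial_\theta(u\eta)+mh$. Apply $H$, and use $Hh=-\eta$
together with Cotlar's identity $2H(\eta H\eta)=(H\eta)^2-\eta^2$. With
$\Gamma=uh-H(u\eta)$ we find
$$\partial_th+\partial_\theta(uh)=h^2-\eta^2-m\eta+\partial_\theta\Gamma .$$
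Suppose $\xi_1\ne\xi_2$. We integrate from $x$ to $y$, and use
$\frac d{dt}(y-x)=\av h(y-x)$ and Lemma \ref{comm}:
$$\frac d{dt}\av h=\av{h^2}-\frac12\av h^2-\av{\eta^2}+\frac12\av\eta^2
-m\av\eta-P(x,y).$$
This is \eqref{two}. The right side is continuous by Lemma \ref{comm}. The case
$\xi_1=\xi_2$ follows by integrating in time and letting $\xi_2\to\xi_1$.
\end{proof}

\subsection{Removing the mean}\label{lens}

By a \emph{normalized flow} on a bounded interval $[0,T)$ we mean a triple
$(\phi,h,\omega)$ of continuous functions on $[0,T)\times\R$ with the following
properties. The maps $\phi(t,\cdot)$ are increasing $C^1$ diffeomorphisms of $\R$,
$\phi(0,\cdot)$ is the identity, \eqref{lag} holds, and \eqref{two} holds with
$m=0$ and a continuous right side, where $P$ is computed from $h$ by \eqref{P}.
We do not require that $h=H\omega$.

A solution with $m=0$ is a normalized flow. The general case reduces to this one
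by the lens transform familiar from the harmonic oscillator. Choose
$t_0\in[0,T)$ with $|m|(T-t_0)\le1$, and put, for $t_0\le t<T$,
$$\lambda(t)=\cos^2\frac{m(t-t_0)}2\in\Big[\frac34,1\Big],\qquad
\tau=\int_{t_0}^t\frac{ds}{\lambda(s)},$$
$$\tilde\phi(\tau,\phi(t_0,\xi))=\lambda\phi(t,\xi),\qquad
\tilde h(\tau,\lambda\theta)=\lambda h(t,\theta)+\lambda',\qquad
\tilde\omega(\tau,\lambda\theta)=\lambda\omega(t,\theta).$$
Then $\tilde J=\lambda J(t,\xi)/J(t_0,\xi)$, and \eqref{lag} holds for the new
triple. The variances and $P$ are multiplied by $\lambda^2$. Moreover
$$\frac d{d\tau}\av{\tilde h}-\frac12\av{\tilde h}^2
=\lambda^2\Big(\frac d{dt}\av h-\frac12\av h^2\Big)
+\lambda\lambda''-\frac12\lambda'^2,
\qquad \lambda\lambda''-\frac12\lambda'^2=-\frac12m^2\lambda^2 .$$
Hence $(\tilde\phi,\tilde h,\tilde\omega)$ is a normalized flow, with initial
values $h(t_0,\cdot)$ and $\omega(t_0,\cdot)$.

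\subsection{Single particles}

In a normalized flow on $[0,T)$, we call the label $\xi$ \emph{active at time
$t$} if
$$(T-t)\,h(t,\phi(t,\xi))\ge1 .$$

\begin{lem}\label{single}
Fix a label in a normalized flow, and write $h(t),\omega(t),J(t)$ for the values
along its trajectory.
\begin{enumerate}
\item[(i)] If $(T-s)h(s)\le1$, then $J(t)<4J(s)$ for all $t\in[s,T)$.
\item[(ii)] If the label is active at time $t$, it is active at all earlier
times.
\item[(iii)] $|\omega(0)|\,|\omega(t)|\le h(0)^2+\omega(0)^2$ for all
$t\in[0,T)$.
\end{enumerate}
\end{lem}

\begin{proof}
Taking $x=y$ in \eqref{two} gives $\dot h\le\frac12(h^2-\omega^2)$. The function
$\rho=J^{-1/2}$ satisfies $\dot\rho=-\frac12h\rho$ and
$\ddot\rho=\frac12(\frac12h^2-\dot h)\rho\ge0$. In the situation of (i),
convexity yields $\rho(t)\ge\rho(s)(1-\frac12(t-s)h(s))>\frac12\rho(s)$, as
required. For (ii), note that whenever $(T-t)h=1$, the derivative of $(T-t)h$ is
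at most $-h/2<0$.

Since $\rho$ is convex, $h$ is positive on an initial interval, possibly empty,
and non-positive afterwards. On the initial interval
$$\frac d{dt}\,\frac{h^2+\omega^2}J=\frac hJ\,(2\dot h-h^2+\omega^2)\le0 ,$$
and $\omega(t)^2/J(t)=|\omega(0)||\omega(t)|$. Afterwards $|\omega|$ does not
increase. This proves (iii).
\end{proof}

\section{Distortion of the Flow Map}

\subsection{A comparison lemma}

Equality holds in \eqref{schwarz} when $u$ is a M\"obius map. The next lemma
compares a general function with this case. The value $\frac13$ of the first
constant matters: we shall need it to be larger than $\frac14$.

\begin{lem}\label{static}
Let $f\in C([0,1])$, $M(r)=\frac1r\int_0^rf$ and $b=M(1)$. Suppose that
$0<b<\gamma$ and that
\begin{equation}\label{statichyp}
\gamma f(r)\le M(r)^2\qquad\text{for all $r\in(0,1]$ with }M(r)\ge b .
\end{equation}
Let $V=\int_0^1(f-b)^2$ and $g(r)=\frac1{1-r}\int_r^1f$. Then
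$$V\ge\frac{b(\gamma-b)^2}{3\gamma},\qquad
V\int_0^1\!\!\int_0^1\frac{(g(r)-g(r'))^2}{(r-r')^2}\,dr\,dr'
\ge2^{-14}\,\frac{b^3(\gamma-b)^4}{\gamma^3}.$$
\end{lem}

\begin{proof}
Put $\beta=\gamma-b$. We have $rM'=f-M$. By \eqref{statichyp}, $M'<0$ wherever
$M=b$. Since $M(1)=b$, it follows that $M>b$ on $(0,1)$. Thus \eqref{statichyp}
applies on all of $(0,1]$, and
$$\frac d{dr}\Big[\frac1r\Big(\frac1M-\frac1\gamma\Big)\Big]
=\frac1{r^2}\Big(\frac1\gamma-\frac f{M^2}\Big)\ge0 .$$
Comparing with the value at $r=1$, we get $M(r)\ge\gamma b/(b+\beta r)$, that is,
$$U(r):=\int_0^r(f-b)\ \ge\ U_*(r):=\frac{b\beta\,r(1-r)}{b+\beta r}.$$
Both $U$ and $U_*$ vanish at $0$ and $1$, and
$U_*'=\gamma b^2(b+\beta r)^{-2}-b$ is decreasing. Therefore
$$V=\int_0^1(U')^2\ge\int_0^1(U_*')^2-2\int_0^1U_*''\,(U-U_*)
\ge\int_0^1(U_*')^2=\frac{b\beta^2}{3\gamma}.$$

Next, $b-g(r)=U(r)/(1-r)$. Set $r_0=b/\gamma$, $\Delta=\beta r_0$ and
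$r_1=\Delta^2/(256V)$. The bound just proved gives $r_1\le3r_0/256$. For
$r_0/2\le r\le r_0$ we have $\beta r\le b$, hence
$b-g(r)\ge b\beta r/(b+\beta r)\ge\Delta/4$. For $0\le r'\le r_1$, the
Cauchy--Schwarz inequality gives $b-g(r')\le2\sqrt{r'V}\le\Delta/8$. The
rectangle $[r_0/2,r_0]\times[0,r_1]$ and its mirror image therefore contribute at
least
$$2\cdot\frac{r_0}2\cdot r_1\cdot\frac{(\Delta/8)^2}{r_0^2}
=\frac{\beta^4r_0^3}{2^{14}V}$$
to the double integral.
\end{proof}

\subsection{The distortion estimate}

For a compact interval $I$ of labels, let $J_I(t)=|\phi(t,I)|/|I|$ be the mean of
$J(t,\cdot)$ over $I$, and let $\av\cdot_I$ denote the mean over $\phi(t,I)$. If
$I$ is a point, these are point values. In either case $J_I(0)=1$ and
$\dot J_I=\av h_IJ_I$.

\begin{prop}\label{dist}
There are absolute constants $C_0\ge4$ and $\varepsilon_0>0$ with the following
property. Consider a normalized flow on $[0,T)$, a compact interval $K$ of
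labels, a time $t_1\in[0,T)$ and a number $\kappa>0$. Assume that
\begin{enumerate}
\item[(a)] at time $0$, $|\omega(x)|\le\kappa$ and
$\frac12(h(x)+h(y))\le\av h_{x,y}+\kappa$ for all $x,y\in K$;
\item[(b)] both endpoints of $K$ are active at time $t_1$;
\item[(c)] $\kappa\int_0^{t_1}J_K\,dt\le\varepsilon_0$, and
$\kappa(T-t)J_K(t)\le\varepsilon_0$ for $0\le t\le t_1$.
\end{enumerate}
Then
\begin{equation}\label{koebe}
\frac{J(t,\zeta)}{J_K(t)}\le C_0\,\frac{J(s,\zeta)}{J_K(s)}
\qquad\text{for }\zeta\in K,\quad0\le s\le t\le t_1 .
\end{equation}
In particular, $J(t,\cdot)\le C_0J_K(t)$ on $K$ for $t\le t_1$.
\end{prop}

\begin{proof}
An absolute constant $C_1$ will be fixed in Step 4. We set
$$C_0=4e^{2C_1},\qquad\varepsilon_0=10^{-5}C_0^{-3}.$$
In this proof the constants implied by $\gtrsim$ are numerical and do not depend
on $C_1$.

Call a closed interval $I\subset K$, possibly a point, active at time $t$ if both
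of its endpoints are. Its interior labels need not be active. By Lemma
\ref{single}(ii), $I$ is then active at all earlier times. Let $a_I\le c_I$ be the
values of $h$ at the two endpoints of $\phi(t,I)$, and define
$$\mu(t)=2\kappa\Big(1+\frac\kappa{\varepsilon_0}\int_0^tJ_K\,ds\Big)
\in[2\kappa,4\kappa],\qquad e_I=\mu J_I,\qquad A_I=\av h_I+e_I .$$
We claim that for every $t\le t_1$ and every $I$ active at time $t$,
\begin{equation}\label{boot}
\sqrt{a_Ic_I}<A_I\qquad\text{and}\qquad\int_0^t(c_I-\av h_I)_+\,ds<C_1 .
\end{equation}
This is trivial when $I$ is a point, and it holds at $t=0$ by (a). The pairs
$(t,I)$ such that $t\le t_1$, $I$ is active at $t$ and \eqref{boot} fails form a
compact set. Let $t_*$ be the smallest time occurring in this set, or $t_*=t_1$
if the set is empty. By continuity, the non-strict form of \eqref{boot} holds
whenever $t\le t_*$ and $I$ is active at $t$. From this we shall deduce the strict
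form for the same $(t,I)$, which shows that the set is empty. From now on
$t\le t_*$.

\medskip
\emph{Step 1. Consequences for the Jacobian.} Suppose that $I$ is active at $t$
and that $J_I$ is non-decreasing on $[0,t]$. We show that
\begin{equation}\label{koebeI}
\frac{J(t,\zeta)}{J_I(t)}\le C_0\frac{J(s,\zeta)}{J_I(s)}
\qquad\text{for }\zeta\in I,\quad 0\le s\le t .
\end{equation}
If $\zeta$ is not active at $s$, this follows from Lemma \ref{single}(i).
Otherwise let $t'$ be the last time in $[s,t]$ at which $\zeta$ is active. The
label $\zeta$ cuts $I$ into intervals $I_\pm$, both active at $t'$, and $\av h_I$
is a convex combination of the two numbers $\av h_{I_\pm}$. Hence
$$\partial_t\log\frac{J(\cdot,\zeta)}{J_I}=h(\cdot,\phi(\cdot,\zeta))-\av h_I
\le\sum_\pm\big(c_{I_\pm}-\av h_{I_\pm}\big)_+ .$$
So $J/J_I$ grows by at most a factor $e^{2C_1}$ between $s$ and $t'$. If $t'<t$,
then $(T-t')h=1$ at this particle, and the ratio grows by at most a further factor
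$4$, by Lemma \ref{single}(i). This proves \eqref{koebeI}.

For an active $I$ we have $A_I\ge\sqrt{a_Ic_I}\ge1/(T-t)$. Thus $\av h_I>0$ as
soon as $(T-t)e_I<1$. For $I=K$ this holds by (c). So \eqref{koebeI} applies to
$K$, and taking $s=0$ gives $J\le C_0J_K$ on $K$. Then every $I\subset K$
satisfies $(T-t)e_I\le4C_0\varepsilon_0<1$. Therefore \eqref{koebeI} applies to
every active $I$, and $J\le C_0J_I$ on $I$.

Fix a nondegenerate active interval $I$, and drop the subscript from
$a,c,e,A$ and $\av\cdot$. Put $\sigma=C_0e$. By (a), \eqref{lag} and the bound
$J\le C_0J_I$,
\begin{equation}\label{small1}
|\omega|\le\sigma\ \text{ on }\phi(t,I),\qquad
e_{I'}\le\sigma\ \text{ for all }I'\subset I .
\end{equation}
Also $\sigma\le4C_0\kappa J_I\le4C_0^2\kappa J_K$. By (c) and the choice of
$\varepsilon_0$,
\begin{equation}\label{small2}
\sigma\le10^{-5}A,\qquad\int_0^t\sigma\,ds\le10^{-5},\qquad
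\dot\mu J_I=\frac{2\kappa^2J_KJ_I}{\varepsilon_0}
\ge\frac{\sigma^2}{8C_0^3\varepsilon_0}\ge(10^4+2)\sigma^2 .
\end{equation}

\medskip
\emph{Step 2. Lower bounds at a fixed time.} Name the endpoints $x,y$ of
$\phi(t,I)$ so that $h(x)=a$ and $h(y)=c$. Put
$$\delta=(c-A)_+,\qquad W=\Var_{x,y}h+10^4\sigma^2 .$$
We claim that
\begin{equation}\label{W}
W\ge\frac3{10}\frac{A\delta^2}c,\qquad\text{and}\qquad
W\,P(x,x)\gtrsim\frac{A^3\delta^4}{c^3}\quad\text{if }\delta\ge100\sigma .
\end{equation}
The first bound is obvious when $\delta<100\sigma$, because $\delta>0$ implies
$A<c$. Let $\delta\ge100\sigma$. We apply Lemma \ref{static} to
$$f(r)=h(y+r(x-y))-\sigma,\qquad\gamma=c-4\sigma .$$
Here $b=\av h-\sigma\ge A-2\sigma\ge0.99A$ and
$\gamma-b\ge\delta-3\sigma\ge0.97\delta$. To check \eqref{statichyp}, let
$M(r)\ge b$. Then
\begin{equation}\label{pt}
c\,(f(r)+\sigma)\le(M(r)+2\sigma)^2 .
\end{equation}
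Indeed, if the particle at $y+r(x-y)$ is active, then \eqref{pt} follows from
\eqref{small1} and the non-strict form of \eqref{boot} for the interval between
this particle and $y$. If it is not active, then $f(r)+\sigma<1/(T-t)\le a$, and
the left side of \eqref{pt} is at most
$ac\le A^2\le(b+2\sigma)^2\le(M(r)+2\sigma)^2$. Now \eqref{pt} and the
Cauchy--Schwarz inequality give
$$f(r)+\sigma\le\frac{(M(r)+2\sigma)^2}{\gamma+4\sigma}
\le\frac{M(r)^2}\gamma+\sigma ,$$
which is \eqref{statichyp}. In Lemma \ref{static} we have $V=\Var_{x,y}h$ and
$g(r)=g_x(y+r(x-y))-\sigma$. The double integral is invariant under affine
changes of variable, so it is at most $2\pi^2P(x,x)$. Since $\gamma\le c$ and
$\frac13\cdot0.99\cdot0.97^2>\frac3{10}$, we obtain \eqref{W}.

\medskip
\emph{Step 3. A decreasing quantity.} Let
$$X=\frac{ac}{A^2}\in(0,1].$$
The product $ac$ does not depend on the ordering of the endpoints, so $X$ is
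$C^1$ in time. We have $\dot e=\av he+\dot\mu J_I$ and
$\frac12\av\omega^2+\Var\omega\le\av{\omega^2}\le\sigma^2$. Hence \eqref{two} and
\eqref{small2} give
$$\dot A\ge\frac12A^2-\frac12e^2+\dot\mu J_I+\Var h-\sigma^2-P(x,y)
\ge\frac12A^2+W-P(x,y).$$
Combining this with \eqref{two} for each endpoint separately, we get
$$-\frac{\dot X}X\ge A-\frac{a+c}2+\frac{2W}A
+\frac{P(x,x)}a+\frac{P(y,y)}c-\frac{2P(x,y)}A .$$
By \eqref{psd},
$$\frac{2P(x,y)}A\le\frac{P(y,y)}c+\frac{cP(x,x)}{A^2}
=\frac{P(y,y)}c+X\frac{P(x,x)}a .$$
Therefore
\begin{equation}\label{X1}
-\frac{\dot X}X\ge A-\frac{a+c}2+\frac{2W}A+(1-X)\frac{P(x,x)}a .
\end{equation}
If $\delta=0$, then $a\le c\le A$ and the right side is positive. If $\delta>0$,
then
$$A-\frac{a+c}2=(1-X)\frac{A^2}{2c}-\frac{\delta^2}{2c},$$
and $\delta^2/(2c)\le\frac53W/A$ by \eqref{W}. In this case \eqref{X1} yields
\begin{equation}\label{X2}
-\frac{\dot X}X\ge\frac13(Q_1+Q_2+Q_3),
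\end{equation}
where
$$Q_1=(1-X)\frac{A^2}c,\qquad Q_2=\frac WA,\qquad
Q_3=\frac{1-X}X\,\frac{c\,P(x,x)}{A^2}.$$
In both cases $\dot X<0$. Hence $X(t)\le X(0)<1$, which is the first inequality
in \eqref{boot}.

\medskip
\emph{Step 4. The integral bound.} At times when $\delta\ge100\sigma$, \eqref{W}
gives
$$Q_2\gtrsim\frac{\delta^2}c,\qquad
Q_2Q_3\gtrsim\frac{1-X}X\,\frac{\delta^4}{c^2}.$$
Since $A+\delta=c$ and $(Q_2+Q_3)^2\ge Q_2^2+Q_2Q_3$, it follows that
$$Q_1+Q_2\gtrsim(1-X)\,c,\qquad Q_2+Q_3\gtrsim X^{-1/2}\,\frac{\delta^2}c .$$
Taking the geometric mean and using \eqref{X2}, we find
$-\dot X/X\gtrsim(1-X)^{1/2}X^{-1/4}\delta$. At all times we have $\dot X<0$ and
$(c-\av h)_+\le\delta+\sigma$. Hence, with a numerical constant $C_2$,
$$(c-\av h)_+\le101\sigma+C_2\,\frac{-\dot X}{X^{3/4}(1-X)^{1/2}} .$$
We integrate in time and use \eqref{small2}:
$$\int_0^t(c-\av h)_+\,ds<1+C_2\int_0^1\frac{dX}{X^{3/4}(1-X)^{1/2}} .$$
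The right side is a finite numerical constant, and we take it as $C_1$. This is
the second inequality in \eqref{boot}.

Thus \eqref{boot} holds up to $t_*=t_1$, and \eqref{koebe} is the case $I=K$ of
\eqref{koebeI}.
\end{proof}

\section{Global Well-posedness}

\subsection{The solution near a zero}

The hypothesis \eqref{L} is used only in the following lemma, which supplies
assumption (a) of Proposition \ref{dist}.

\begin{lem}\label{zero}
Let $\win$ be as in Theorem \ref{circle} or Theorem \ref{line}. Let $t_0$ be a
time at which the solution exists, and let $z_0$ be a zero of
$\omega(t_0,\cdot)$. There is $L>0$ such that at time $t_0$, for all
sufficiently small $r$ and all $x,y\in[z_0-r,z_0+r]$,
$$|\omega(x)|\le Lr,\qquad E(x,y):=\tfrac12(h(x)+h(y))-\av h_{x,y}\le Lr .$$
\end{lem}

\begin{proof}
By \eqref{lag}, $z_0=\phi(t_0,z)$ for a zero $z$ of $\win$. Constants below may
depend on the solution, on $z$ and on $t_0$, but not on $r\in(0,1)$.

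We begin at time $0$. Let $v=\partial_\theta\win$. By \eqref{L} and
$v\in L^2(\Omega)$, we have $\int_{|\theta-z|<R}v^2\lesssim R$, and hence
$\int_{|\theta-z|<R}|v|\lesssim R$, for all $R>0$. In particular
$|\win|\lesssim r$ on $[z-r,z+r]$. Write $v=v_1+v_2$, where $v_1$ is the part of
$v$ within distance $2r$ of $z$ in $\Omega$. Then
$\|Hv_1\|_{L^2}\lesssim r^{1/2}$. For $|x-z|\le r$, a dyadic decomposition gives
$$|Hv_2(x)-Hv_2(z)|\lesssim r\int_\Omega
\frac{|v_2(\theta)|}{\operatorname{dist}(\theta,z)^2}\,d\theta
\lesssim r\sum_{j\ge1}\frac1{2^jr}\lesssim1 .$$
Thus $\int_{z-r}^{z+r}|\partial_\theta h-Hv_2(z)|\,d\theta\lesssim r$, so on
$[z-r,z+r]$ the function $h$ differs from an affine function by $O(r)$. Since $E$
vanishes for affine functions, $E\lesssim r$ there.

Now follow two particles $x,y$ with labels in $[z-r,z+r]$. By \eqref{two} and
$2P(x,y)\le P(x,x)+P(y,y)$,
$$\dot E\le\av hE+\tfrac14(h(x)-\av h)^2+\tfrac14(h(y)-\av h)^2+\av{\omega^2}.$$
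On $[0,t_0]$ the functions $J$ and $1/J$ are bounded, and $h$ is bounded in
$H^1\subset C^{1/2}$. Hence $|\omega|\lesssim r$ between $x$ and $y$, and the last
three terms are $O(r)$. Gronwall's inequality gives $E\lesssim r$ at time $t_0$.
The lemma follows, because $\phi(t_0,\cdot)$ is bi-Lipschitz.
\end{proof}

\subsection{The circle}

\begin{proof}[Proof of Theorem \ref{circle}]
Suppose that the maximal existence time is finite. By Lemma \ref{local}, we
reach a contradiction if we show that $\omega$ stays bounded. We pass to the
normalized flow of Section \ref{lens}, and denote it again by $(\phi,h,\omega)$,
on $[0,T)$. Since $\frac34\le\lambda\le1$, it suffices to bound the new $\omega$.
The conclusion of Lemma \ref{zero} holds at every zero of $\omega(0,\cdot)$. With
$D=2\pi$ we have
\begin{equation}\label{length}
|\phi(t,K)|\le D
\end{equation}
for every interval $K$ of length at most $2\pi$.

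The function $\omega(t,\phi(t,\xi))$ is periodic in $\xi$. By compactness, it is
enough to show that every label $z$ has a neighborhood on which this function is
bounded uniformly in $t<T$.

\emph{Case 1: $\omega(0,z)\ne0$.} The bound follows from Lemma \ref{single}(iii).

\emph{Case 2: $z$ is not active at some time $s$.} Nearby labels are not active
at time $s$ either, and the bound follows from Lemma \ref{single}(i) and
\eqref{lag}.

\emph{Case 3: $\omega(0,z)=0$ and $z$ is active at all times.} Take $L$ from Lemma
\ref{zero}, and put
$$\ell_r(t)=\min\big\{D,\ |\phi(t,[z-r,z+r])|\big\}.$$
These functions are bounded by $D$, and they tend to $0$ as $r\to0$, uniformly on
compact subsets of $[0,T)$. So we can fix $r>0$, small enough for Lemma
\ref{zero}, such that
\begin{equation}\label{r}
L\int_0^T\ell_r\,dt\le\varepsilon_0,\qquad
L\sup_{0\le t<T}(T-t)\ell_r(t)\le\varepsilon_0 .
\end{equation}
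Let $0<|\xi-z|\le r$. Let $K$ be the interval with endpoints $z$ and $\xi$, and
put $\kappa=L|K|$. Suppose that $\xi$ is active at a time $t_1$. By
\eqref{length}, we have $\kappa J_K=L|\phi(t,K)|\le L\ell_r$ on $[0,t_1]$. Thus
assumptions (a), (b) and (c) of Proposition \ref{dist} hold, and
$$|\omega(t_1,\phi(t_1,\xi))|\le\kappa J(t_1,\xi)\le C_0\kappa J_K(t_1)
=C_0L\,|\phi(t_1,\xi)-\phi(t_1,z)|\le C_0LD .$$
If $\xi$ has a last active time, then by Lemma \ref{single}(i) its vorticity grows
by at most a factor $4$ afterwards. If $\xi$ is never active, its vorticity stays
below $4Lr$ in absolute value. The vorticity of the label $z$ is zero. This gives
the required bound on $[z-r,z+r]$.

Hence the solution is global. Uniqueness and the persistence of regularity are
contained in Lemma \ref{local}. Lipschitz functions satisfy \eqref{L}, and
$H^s\subset C^1$ for $s>\frac32$.
\end{proof}

\subsection{The whole line}

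\begin{proof}[Proof of Theorem \ref{line}]
Here $m=0$, so the solution itself is a normalized flow on $[0,T)$. We need only
consider labels in the convex hull of the support of $\win$, which is compact.
The preceding proof then shows that $\omega$ is bounded, contradicting Lemma
\ref{local}, provided that in Case 3 the bound \eqref{length} holds for some
constant $D$ as long as $\xi$ is active. This is the case if the diameter of the
support stays bounded, which proves the first assertion.

Suppose next that \eqref{expand} fails. On compact subintervals of $[0,T)$, the
measure in \eqref{expand} is bounded by Chebyshev's inequality. So there is $N>0$
such that
$$\big|\{\theta:(T-t)h(t,\theta)\ge1\}\big|\le N\qquad\text{for all }t<T .$$
In Case 3 we take $D=32C_0N$ and choose $r<D/8$ satisfying \eqref{r}. Suppose
that $|\phi(t,K)|$ reaches $D$ while $\xi$ is still active, and let $t_1$ be the
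first time at which it does so. Then Proposition \ref{dist} applies on $[0,t_1]$.
Pick $s<t_1$ with $|\phi(s,K)|=D/8$. By \eqref{koebe},
$J(t_1,\cdot)\le8C_0J(s,\cdot)$ on $K$. By Lemma \ref{single}(i), all labels in
$$S=\{\zeta\in K:J(t_1,\zeta)\ge4J(s,\zeta)\}$$
are active at time $s$, so $|\phi(s,S)|\le N$. Therefore
$$D=\int_KJ(t_1,\zeta)\,d\zeta\le4|\phi(s,K)|+8C_0|\phi(s,S)|
\le\frac D2+\frac D4,$$
which is impossible. Hence \eqref{length} holds as long as $\xi$ is active, and we
again contradict Lemma \ref{local}. This proves \eqref{expand}.

For $1\le p<\infty$ the Hilbert transform is of weak type $(p,p)$, so the measure
in \eqref{expand} is at most $C_p(T-t)^p\|\omega(t,\cdot)\|_{L^p}^p$. This gives
the statement about $L^p$ norms. Finally, if $\win$ has one sign, then so does
$\omega$, by \eqref{lag}. Since $\int\omega\,d\theta$ is conserved,
$\|\omega\|_{L^1}$ is constant, and $T$ cannot be finite.
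\end{proof}

\section{Appendix}

We record the standard local theory used above.

\begin{lem}\label{local}
Let $\win\in H^1(\Omega)$, with compact support if $\Omega=\R$. Then \eqref{DG}
has a unique maximal solution $\omega\in C([0,T);H^1)\cap C^1([0,T);L^2)$, where
on $\R$ the support is required to be bounded on compact time intervals. The
integral $\int_\Omega\omega\,d\theta$ is conserved. If $T<\infty$, then
$\sup_{t<T}\|\omega(t,\cdot)\|_{L^\infty}=\infty$. If $\win\in H^s(\Sc)$ with
$s>1$, then the solution stays in $H^s$ on $[0,T)$.
\end{lem}

\begin{proof}
On $\Sc$ these facts are known; see \cite{OSW,BKP} and, for data of arbitrary
mean, \cite[Section 3]{HQS}. We recall the argument on $\R$, where the iteration
is of the same kind as in \cite{LLR}.

Starting from $\omega^0=\win$, solve
$\partial_t\omega^{n+1}+u^n\partial_\theta\omega^{n+1}=\omega^{n+1}H\omega^n$ with
datum $\win$ along characteristics. The derivative
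$v^{n+1}=\partial_\theta\omega^{n+1}$ satisfies
\begin{equation}\label{veq}
\partial_tv^{n+1}+u^n\partial_\theta v^{n+1}=\omega^{n+1}Hv^n ,
\end{equation}
so $\frac d{dt}\|\omega^{n+1}\|_{H^1}\lesssim
\|\omega^n\|_{H^1}\|\omega^{n+1}\|_{H^1}$. On a time interval depending only on
$\|\win\|_{H^1}$, the iterates are therefore bounded in $H^1$. Since
$|u^n(\theta)|\le\|H\omega^n\|_{L^\infty}|\theta|$, their supports lie in a fixed
interval $[-R,R]$. On this interval
$|u^{n}-u^{n-1}|\le R^{1/2}\|\omega^n-\omega^{n-1}\|_{L^2}$. Hence
$d_n=\|\omega^{n+1}-\omega^n\|_{L^2}$ obeys $\dot d_n\le C(d_n+d_{n-1})$ with
$d_n(0)=0$, and $\sum d_n$ converges uniformly. The limit solves \eqref{DG}.
Integrating the limit of \eqref{veq} along characteristics shows that it is
continuous in $H^1$. The same $L^2$ estimate gives uniqueness, and
$\frac d{dt}\int\omega=2\int\omega H\omega=0$.

For the solution itself, the equations for $\omega$ and $\partial_\theta\omega$
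give
$$\frac d{dt}\|\omega\|_{H^1}\lesssim
\big(\|H\omega\|_{L^\infty}+\|\omega\|_{L^\infty}\big)\|\omega\|_{H^1}.$$
Splitting the integral defining $H\omega$ at distances $\epsilon$ and
$1/\epsilon$, with $\epsilon=(2+\|\omega\|_{H^1})^{-2}$, we get
$\|H\omega\|_{L^\infty}\lesssim1+\|\omega\|_{L^\infty}\log(2+\|\omega\|_{H^1})$.
So if $\omega$ is bounded on a finite time interval, then $\|\omega\|_{H^1}$ is
bounded there too, and the solution can be continued.
\end{proof}

\end{document}
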